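\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem*{MainTheorem}{Main Theorem}
\newtheorem{Theorem}{Theorem}
\newtheorem{Claim}[Theorem]{Claim}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}

\newcommand\C{\mathbb{C}}
\newcommand\CP{\mathbb{CP}}
\newcommand\Fol{\mathcal{F}}
\newcommand\cf{\mathfrak{c}}
\newcommand\Sing{\operatorname{Sing}}
\newcommand\tr{\operatorname{tr}}
\renewcommand\Re{\operatorname{Re}}
\renewcommand\Im{\operatorname{Im}}
\newcommand\pa{\partial}
\newcommand\opa{\overline\partial}

\title[Global minimality in projective space]{Global minimality of real hypersurfaces in complex projective space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
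We prove that every compact connected real hypersurface of class $C^2$ in $\CP^n$, $n\geq 2$, consists of a single CR orbit. More generally, a real hypersurface of class $C^{1,\alpha}$ for all $\alpha<1$ contains no compact lamination by complex hypersurfaces, not even one with Cantor transversals.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Sigma$ be a compact connected real hypersurface of class $C^2$ in a complex manifold of dimension at least two. Two points of $\Sigma$ lie in the same \emph{CR orbit} if they are joined by a piecewise $C^1$ curve tangent to $T\Sigma\cap iT\Sigma$. One calls $\Sigma$ \emph{globally minimal} if there is only one orbit. Whether this is automatic depends on the ambient manifold.

\medskip
In $\C^n$ it is automatic, by a theorem of J\"oricke \cite{J}. For $\CP^n$ the question arose in the work of Sarkis \cite{Sa} and of Dwilewicz and Merker \cite{DM} on the Hartogs--Bochner phenomenon, and it has remained open; see also the survey \cite{MP}. A hypersurface that is not globally minimal contains a compact lamination by complex hypersurfaces. If the lamination fills $\Sigma$, then $\Sigma$ is Levi-flat. But it may also have Cantor transversals, and then nothing is known about the Levi form on the rest of $\Sigma$.

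\medskip
We exclude both possibilities, under a weaker regularity assumption.

\begin{MainTheorem}
Let $n\geq 2$, and let $\Sigma\subset\CP^n$ be a locally closed real hypersurface which is of class $C^{1,\alpha}$ for every $\alpha<1$. Then $\Sigma$ contains no compact lamination by complex hypersurfaces. In particular, every compact connected real hypersurface of class $C^2$ in $\CP^n$ is globally minimal.
\end{MainTheorem}

Earlier results concern the Levi-flat case. For $n\geq3$, Levi-flat hypersurfaces were excluded by Lins Neto \cite{LN} in the real analytic class, by Siu \cite{Siu} in the smooth class, and by Cao and Shaw \cite{CS} in the Lipschitz class. For $n=2$, Deroin \cite{De} excluded those with an absolutely continuous harmonic current, but the survey \cite{Sh} records even the real analytic case as open.

\medskip
A related question, due to Camacho, Lins Neto and Sad \cite{CLS}, asks whether a holomorphic foliation of $\CP^2$ can have a compact invariant set without singular points. Corr\^ea and Reis \cite{CR} recently ruled this out for the Jouanolou foliations and their small perturbations. We need the answer for all foliations, and we prove it along the way.

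\medskip
Here is an outline of the argument. Suppose that $M\subset\Sigma$ is a minimal lamination. Locally its leaves are graphs $t=\varphi(z)$, and their slope $d\varphi$ is a function on $M$. Since $M$ may be transversely a Cantor set, we study the divided differences of the slope in the variable $t$. They are holomorphic in $z$. The hypersurface $\Sigma$ provides estimates in orders one and two (\S\ref{step1}).

The central step is a theorem of Chow type: these two estimates force $M$ to be invariant under an algebraic foliation $\Fol$ (\S\ref{step2}). The maximum principle moves the largest divided difference to the edge of a chart. When we recenter the chart there, the curvature of the Fubini--Study metric makes it larger by a definite factor. The gain absorbs the nonlinear terms of the coordinate change in all orders at once. So the divided differences grow at most geometrically, and Newton's series extends the slope holomorphically.

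For $n\geq3$ a known theorem now gives a contradiction. For $n=2$ we glue the Poincar\'e metrics of the transversals of $\CP^2\setminus M$ into a complete K\"ahler metric, and we solve a Liouville equation for it (\S\ref{step3}). This is the Hermitian--Einstein equation for the Higgs bundle defined by $\Fol$. An integration by parts in the manner of Simpson's Bogomolov inequality \cite{Sim}, together with Bott's vanishing \cite{BB}, gives $N_\Fol^2\leq0$, which is absurd (\S\ref{step4}).

\subsection*{Notations and conventions}
The letters $C$ and $c$ stand for positive constants that may change from line to line. Both $f=O(g)$ and $f\lesssim g$ mean $|f|\leq Cg$. Vectors and covectors in a chart carry the Euclidean norm unless a metric is indicated.

\section{Preliminaries}

We collect here what we need about laminations, divided differences, foliations and Poincar\'e metrics.

\subsection{Laminations and CR orbits}\label{sect:lam}

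\begin{Definition}
A nonempty compact set $M\subset\CP^n$ is a \emph{lamination} (by complex hypersurfaces) if it is a disjoint union of connected, injectively immersed complex hypersurfaces, its \emph{leaves}, with the following property. Near each of its points, in suitable holomorphic coordinates $(z,t)\in\C^{n-1}\times\C$, the set $M$ is the union of a uniformly bounded family of disjoint holomorphic graphs $t=\varphi(z)$ over a fixed ball, and each graph is open in a leaf.
\end{Definition}

By the theorems of Montel and Hurwitz, the graph through a point depends continuously on the point. Every lamination contains a \emph{minimal} one, in which all leaves are dense. A minimal lamination is connected. It is either one compact leaf or \emph{perfect}, which means that no graph is isolated in its family.

\begin{Proposition}[cf.\ \cite{J,MP}]\label{prop:orbits}
A compact connected real hypersurface $\Sigma\subset\CP^n$ of class $C^2$ that is not globally minimal contains a lamination.
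\end{Proposition}

\begin{proof}
By Sussmann's orbit theorem (see \cite{MP} for this regularity), a CR orbit is an immersed $C^1$ submanifold whose tangent spaces contain $H=T\Sigma\cap iT\Sigma$. So it is either open in $\Sigma$ or a complex hypersurface. The union $M$ of the orbits that are not open is compact, and it is nonempty because $\Sigma$ is connected. Near $x\in M$ take coordinates with $H_x=\{t=0\}$. Lifting segments of the $z$-space to curves tangent to $H$, we obtain through each nearby point of $M$ a $C^1$ graph over a fixed ball. It lies in the orbit of that point, hence is open in the orbit and holomorphic. Two such graphs that meet must coincide.
\end{proof}

Let $M$ be a lamination and $x\in M$. An \emph{adapted chart} at $x$ is the image of the standard affine chart $[1:z:t]$ under a unitary transformation, such that $x$ is the origin and the leaf through $x$ is tangent to $\{t=0\}$. By compactness, the following holds in all adapted charts once $r>0$ is small. The leaf through any point $(0,t)\in M$ with $|t|\leq r$ contains a graph $t=\varphi(z)$ through that point, defined on $|z|<2r$, with $|d\varphi|\leq1$. These graphs cover $M\cap\{|z|,|t|<r/2\}$. We call them the \emph{plaques} of the chart.

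\subsection{Divided differences}

Let $f$ be a scalar or vector valued function on distinct points $t_0,\dots,t_k\in\C$. Its divided difference
\[
f[t_0,\dots,t_k]=\sum_{i=0}^k\frac{f(t_i)}{\prod_{j\neq i}(t_i-t_j)}
\]
is symmetric in the points. We use four classical facts.
\begin{enumerate}
\item[(D1)] $f[t_0,\dots,t_k]=\bigl(f[t_1,\dots,t_k]-f[t_0,\dots,t_{k-1}]\bigr)/(t_k-t_0)$.
\item[(D2)] The polynomial $\sum_{j=0}^k f[t_0,\dots,t_j]\prod_{i<j}(t-t_i)$ agrees with $f$ at $t_0,\dots,t_k$.
\item[(D3)] $(fg)[t_0,\dots,t_k]=\sum_{j=0}^k f[t_0,\dots,t_j]\,g[t_j,\dots,t_k]$.
\item[(D4)] If $f$ is holomorphic on a closed disc with all $t_j$ in its interior, then $f[t_0,\dots,t_k]=\frac1{2\pi i}\oint f(t)\prod_j(t-t_j)^{-1}dt$.
\end{enumerate}

For a tuple $P=(\varphi_0,\dots,\varphi_k)$ of distinct plaques of an adapted chart, we call $k$ the \emph{order} of $P$ and put
\[
D(P)=\sum_{i=0}^k\frac{d\varphi_i}{\prod_{j\neq i}(\varphi_i-\varphi_j)},\qquad
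\delta(P)=\max_{i,j}|\varphi_i-\varphi_j|.
\]
Thus $D(P)(z)$ is the divided difference of the slope along the vertical line over $z$. It is holomorphic in $z$, and $\log\delta(P)$ is plurisubharmonic.

\subsection{Holomorphic foliations}

A codimension one holomorphic foliation $\Fol$ is given by local holomorphic $1$-forms $\eta_\mu$ with $\eta_\mu\wedge d\eta_\mu=0$ and $\eta_\mu=g_{\mu\nu}\eta_\nu$, where the $g_{\mu\nu}$ are units. Their zeros form a set $\Sing(\Fol)$ of codimension at least two, and the $g_{\mu\nu}$ define the normal bundle $N_\Fol$. On $\CP^n$ one has $N_\Fol=\mathcal O(d+2)$ with $d\geq0$. We quote two results.

\begin{Theorem}[see \cite{LN}]\label{thm:ext}
A meromorphic function on a neighborhood of a lamination $M\subset\CP^n$, $n\geq2$, agrees near $M$ with a rational function.
\end{Theorem}

Indeed, $\CP^n\setminus M$ is locally the interior of an intersection of complements of graphs, so it is locally pseudoconvex. Its components are then Stein, by Fujita \cite{Fu} and Takeuchi \cite{Ta}, and the Hartogs--Levi extension theorem applies to each of them.

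\begin{Theorem}[Lins Neto \cite{LN} for $\CP^n$; Adachi--Brinkschulte \cite{AB} in general]\label{thm:high}
On a compact complex manifold of dimension at least three, a codimension one holomorphic foliation with ample normal bundle has no nonempty compact invariant set disjoint from its singular set.
\end{Theorem}

Now let $\Fol$ be a foliation on a compact K\"ahler surface $(X,\omega)$, and put $S=\Sing(\Fol)$. A \emph{weight} $\psi$ on an open set is a family of smooth real functions $\psi_\mu$ with $e^{\psi_\mu}|g_{\mu\nu}|^2=e^{\psi_\nu}$. It defines global real $(1,1)$-forms
\[
T=e^\psi\, i\eta\wedge\overline\eta,\qquad \Theta=i\pa\opa\psi,\qquad F=\Theta-T.
\]
Away from $S$, there is a unique $(1,0)$-form $\xi$, orthogonal to $\eta$ with respect to $\omega$, such that $d\eta+\pa\psi\wedge\eta=\xi\wedge\eta$. It is also globally defined. In a foliated chart $(z,t)$ with $\eta=dt$ we have
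\begin{equation}\label{eq:xi}
\xi=\psi_z\,\beta,\qquad \xi\wedge d\xi=\psi_z^2\,\beta\wedge d\beta,
\end{equation}
where $\psi_z=\pa\psi/\pa z$, and $\beta\equiv dz \pmod{dt}$ is a smooth form that does not depend on $\psi$.

The next lemma combines Bott's vanishing \cite{BB} with the formula for $i\pa\opa T$ used by Demailly \cite{Dem}.

\begin{Lemma}\label{lem:CW}
Let $\psi$ be a weight on an open set $\Omega\supset S$. If $\chi\in C_c^\infty(\Omega)$ is nonnegative and equal to $1$ near $S$, then
\[
4\pi^2N_\Fol^2\leq\int\chi\,F\wedge F+\int d\chi\wedge\Gamma,
\qquad\text{where }\Gamma=\xi\wedge d\xi-2i\,\xi\wedge F.
\]
\end{Lemma}

\begin{proof}
Consider the smooth form $Q=\Theta\wedge\Theta-2i\pa\opa T$ on $\Omega$. In a foliated chart we have $T\wedge T=0$ and $i\pa\opa T=(\Theta+i\xi\wedge\overline\xi)\wedge T$. Hence
\[
Q=F\wedge F-2i\xi\wedge\overline\xi\wedge T\leq F\wedge F,
\]
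and the inequality persists on $S$ by continuity.

In the same chart $\pa\psi-\xi$ is divisible by $dt$, and so is its differential $i\Theta-d\xi$. The square of the latter vanishes, so $\Theta\wedge\Theta=d(\xi\wedge d\xi-2i\xi\wedge\Theta)$. Also $\pa T=\xi\wedge T$, whence $i\pa\opa T=-i\,d(\xi\wedge T)$. Therefore $Q=d\Gamma$ on $\Omega\setminus S$.

By Stokes' theorem, the number $I=\int\chi Q+\int d\chi\wedge\Gamma$ does not depend on $\chi$. So it depends only on the germ of $\psi$ at $S$. Extend this germ to a weight on all of $X$ and take $\chi=1$. This gives $I=\int_X\Theta\wedge\Theta=4\pi^2N_\Fol^2$.
\end{proof}

\subsection{Poincar\'e metrics}

The \emph{Poincar\'e form} of a hyperbolic open subset of $\C$ is the form $T=e^\psi i\,dt\wedge d\bar t$ that is complete on each component and satisfies $i\pa\opa\psi=T$. Let $\Delta$ be the unit disc.

\begin{Lemma}\label{lem:poincare}
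Let $K\subset\Delta$ be relatively closed, and let $T$ be the Poincar\'e form of $\Delta\setminus K$.
\begin{enumerate}
\item Let $D'\Subset D\subset\Delta$ be open, and let $e^uT$ be the Poincar\'e form of $D\setminus K$. Then, on $D'\setminus K$, the functions $u$ and $|du|_T$ tend to $0$ with the distance to $K$, and they are square integrable with respect to $T$.
\item Let $O\Subset\Delta$ be an open disc disjoint from $K$, and suppose that $\pa O$ contains a nonisolated point of $K$. Then $\int_OT=\infty$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(1) Choose $D''$ with $D'\Subset D''\Subset D$. Let $\rho(t)\leq\infty$ be the $T$-distance from $t$ to $(\Delta\setminus K)\setminus D$. The universal covering centered at $t$ maps the hyperbolic ball of radius $\rho(t)$ into $D\setminus K$. By the Schwarz lemma, $0\leq u(t)\leq\epsilon(\rho(t))$ for a universal function $\epsilon$ that decreases to $0$. The function $\rho$ has a positive lower bound on $D''\setminus K$. For every $y\in K$, the form $T$ dominates the Poincar\'e form of $\Delta\setminus\{y\}$, so $\rho(t)\to\infty$ uniformly as $t\in D''$ approaches $K$. Thus $u$ is bounded on $D''\setminus K$ and tends to $0$ at $K$. Since
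\[
i\pa\opa u=(e^u-1)T,
\]
the interior gradient estimate on unit balls of the universal covering gives $|du|_T\to0$ as well.

Take $\chi\in C_c^\infty(D'')$ equal to $1$ on $D'$, and put $v=\max(u-\varepsilon,0)$ with $\varepsilon>0$. Then $\chi^2v$ has compact support in $D''\setminus K$. Testing the equation against it, we obtain
\[
\int\chi^2\bigl(v^2T+\tfrac12 i\pa v\wedge\opa v\bigr)\leq 2\int u^2\,i\pa\chi\wedge\opa\chi<\infty.
\]
Now let $\varepsilon\to0$.

(2) Let $y\in\pa O$ be the given point. Take $y'\in K$ close to $y$, and put $\varrho=|y'-y|>0$. Comparison with $\C\setminus\{y,y'\}$ and scaling give $T\geq c\varrho^{-2}i\,dt\wedge d\bar t$ for $|t-y|<\varrho$. So the part of $O$ where $\varrho/2<|t-y|<\varrho$ has $T$-area at least a fixed positive constant. Infinitely many of these parts are disjoint.
\end{proof}

\section{Proof of the Main Theorem}

By Proposition \ref{prop:orbits}, only the first assertion needs proof. Suppose that $\Sigma$ contains a lamination $M$, which we may take minimal. If $M$ were a compact leaf, its normal bundle would contain the real line subbundle $T\Sigma/TM$. The square of the normal bundle would then be topologically trivial, although it is ample. So $M$ is perfect.

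Fix $r\leq1/4$ as in \S\ref{sect:lam}. By shrinking $r$ we can also arrange the following in every adapted chart. After a rotation of the coordinate $t$, the set $\Sigma\cap\{|z|<2r,\ |t|<4r\}$ lies in a graph
\[
\Im t=h(z,\Re t),\qquad |z|<2r,\quad|\Re t|<4r,
\]
with $|dh|\leq1$, and all these graphs lie in one compact subset of $\Sigma$. Now put $q=(1+r^2)^{-1/2}$ and fix $\alpha$ such that
\begin{equation}\label{eq:alpha}
\tfrac12\leq\alpha<1,\qquad 2^{1-\alpha}q\leq1.
\end{equation}
The functions $h$ are uniformly bounded in $C^{1,\alpha}$.

\subsection{First step}\label{step1}
We begin with the divided differences of orders one and two. As in the work of Barrett and Forn\ae ss \cite{BF} on Levi foliations, a derivative is gained by estimating a holomorphic function through its imaginary part.

\begin{Claim}\label{claim:low}
There is $L\geq1$ such that, in every adapted chart and for $|z|\leq r$,
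\[
|D(P)|\leq L\ \text{ if $P$ has order one},\qquad
|D(P)|\,\delta(P)^{1-\alpha}\leq L\ \text{ if $P$ has order two}.
\]
\end{Claim}

\begin{proof}
Let $v_1=\varphi_1-\varphi_0$ be the difference of two distinct plaques. Then $\Im v_1=\kappa_1\Re v_1$, where $\kappa_1(z)$ is the mean of the derivative of $h(z,\cdot)$ between $\Re\varphi_0(z)$ and $\Re\varphi_1(z)$. Since $v_1$ has no zeros, neither has $\Re v_1$. So a branch of $\log(\pm v_1)$ is holomorphic on $|z|<2r$ and has the bounded imaginary part $\arctan\kappa_1$. Hence $D(\varphi_0,\varphi_1)=dv_1/v_1$ is uniformly bounded on $|z|\leq3r/2$. In particular, $\delta(P)$ varies only by a bounded factor on this ball, for every $P$.

Let $P=(\varphi_0,\varphi_1,\varphi_2)$, and define $\kappa_2$ from $v_2=\varphi_2-\varphi_1$ in the same way. Then $|\kappa_2-\kappa_1|\lesssim\delta(P)^\alpha$. Applying the same reasoning to $\log(\pm v_2/v_1)$, we get
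\[
|dv_2/v_2-dv_1/v_1|\lesssim\delta(P)^\alpha\qquad\text{on }|z|\leq r.
\]
At a given $z$, label the plaques so that $|\varphi_2-\varphi_0|=\delta(P)$, and use (D1).
\end{proof}

We shall often use the first bound in the form
\begin{equation}\label{eq:harnack}
|d\log(\varphi_1-\varphi_0)|\leq L\qquad\text{on }|z|\leq r.
\end{equation}

\subsection{Second step}\label{step2}
Our next aim is to show that $M$ is invariant under a holomorphic foliation of $\CP^n$. This rests on the following estimate.

\begin{Claim}\label{claim:all}
There is $R\geq1$ such that, in every adapted chart, every tuple $P$ of order $k\geq1$ satisfies
\begin{equation}\label{eq:all}
|D(P)|\leq LR^{k-1}\qquad\text{on }|z|\leq r.
\end{equation}
\end{Claim}

A \emph{configuration} $\cf$ of order $k$ consists of an adapted chart, a tuple $P$ of order $k$ in it, and a point $z$ with $|z|\leq r$. For $\theta\in[0,1]$ put
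\[
\delta(\cf)=\delta(P)(z)\leq1,\qquad W_\theta(\cf)=|D(P)(z)|\,\delta(\cf)^\theta.
\]
Let $\gamma=q^{1/2}<1$.

\begin{Lemma}\label{lem:step}
There are constants $R\geq1$ and $c_0\in(0,1)$ with the following property. Let $k\geq2$, assume \eqref{eq:all} in orders $1,\dots,k-1$, and let $\theta\in[0,1]$ satisfy $k-1-\theta\geq\alpha$. If $\cf$ is a configuration of order $k$ with $W_\theta(\cf)>LR^{k-1}$, then there is a configuration $\cf'$ of order $k$ such that
\[
\delta(\cf')\geq c_0\,\delta(\cf),\qquad
W_\theta(\cf)-LR^{k-1}\leq\gamma\bigl(W_\theta(\cf')-LR^{k-1}\bigr).
\]
\end{Lemma}

\begin{proof}
We shall choose a large number $\Lambda$ and then a large $R\geq\Lambda^2$. All other constants in this proof depend only on $n$, $r$ and $L$.

\smallskip
\emph{Moving to the edge of the chart.}
Let $P=(\varphi_0,\dots,\varphi_k)$ be the tuple of $\cf$. The function $|D(P)|\delta(P)^\theta$ is plurisubharmonic, so its maximum on $|z|\leq r$ is attained at some $z'$ with $|z'|=r$. By \eqref{eq:harnack}, $\delta(P)(z')\geq e^{-2rL}\delta(\cf)$. If we had $\delta(P)(z')\geq2/R$, then (D1) would give $|D(P)(z')|\leq LR^{k-1}$, against the assumption on $\cf$. Hence $\delta(P)(z')<2/R$. Put
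\[
t_i=\varphi_i(z'),\qquad x_i=(z',t_i),\qquad a'=d\varphi_0(z').
\]

\smallskip
\emph{Recentering.}
Let $(w,s)$ be an adapted chart at $x_0$. The line $\ell=\{z=z'\}$ becomes $\{w=s\mathbf e\}$ for some $\mathbf e\in\C^{n-1}$. On $\ell$, the coordinate $t$ is a M\"obius function of $s$; let $\lambda$ be its derivative at $s=0$.

The hyperplane through $(w,s)$ with equation $ds=b\cdot dw$ has homogeneous coordinates $[b\cdot w-s:-b:1]$. Its slope in the first chart is therefore
\[
a=A/B,
\]
where the covector $A$ and the scalar $B$ are affine functions of $(b\cdot w-s,\,b)$. Since $x_0$ stays in a bounded part of the first chart and $|a'|\leq1$, these coordinate changes lie in a compact family. So $\mathbf e$, $\lambda^{\pm1}$, $1/B(0)$ and the coefficients of $A$ and $B$ are bounded, and the M\"obius functions are uniformly bounded on a fixed disc.

At $x_0$ we have $dt-a'\cdot dz=\lambda\,ds$. Hence the derivative of $b\mapsto a$ at $(w,s,b)=0$ is
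\[
J\colon b\longmapsto\lambda\,b\circ E,\qquad\text{where }E\zeta=dw(\zeta,a'\cdot\zeta).
\]
Normalize the Fubini--Study metric to be Euclidean at the center of each adapted chart. At $x_0$, Fubini--Study lengths are at most $q$ times the Euclidean lengths of the first chart. Now $|E\zeta|$ is the Fubini--Study length of $(\zeta,a'\cdot\zeta)$, and $|\lambda|^{-1}$ is the Fubini--Study distance from $\pa/\pa t$ to the tangent space of the leaf. Thus
\[
c\leq\|E\|\leq q(1+|a'|^2)^{1/2},\qquad|\lambda|^{-1}\leq q(1+|a'|^2)^{-1/2}.
\]
Put $\nu=k-1-\theta$, so that $\nu\geq\max(\alpha,k-2)$. By \eqref{eq:alpha},
\begin{equation}\label{eq:gain}
|\lambda|^{-\nu}\|E\|\leq q^{\nu+1}2^{(1-\alpha)/2}\leq q^{\nu+1/2}\leq q^{k/2}.
\end{equation}

\smallskip
\emph{The plaques in the new chart.}
Write $x_i=(w_i,s_i)$, with $w_i=s_i\mathbf e$ and $s_i=O(1/R)$. For large $R$, each $x_i$ lies on a plaque $s=\sigma_i(w)$. The function $\sigma_0$ vanishes to second order at $0$, and $\sigma_i-\sigma_0=O(1/R)$ at $w_i$. Cauchy's estimates and \eqref{eq:harnack} give, for $|w|\leq r$,
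\begin{equation}\label{eq:sigma}
\sigma_i(w)=O(R^{-1}+|w|^2),\qquad d\sigma_i(w)=O(R^{-1}+|w|).
\end{equation}
Consequently
\[
\sigma_i(w_i)-\sigma_j(w_i)=s_i-s_j-\bigl(\sigma_j(w_i)-\sigma_j(w_j)\bigr)=(s_i-s_j)(1+O(1/R)).
\]
So the $\sigma_i$ are distinct and form a tuple $P'$ of order $k$. Using \eqref{eq:harnack} to pass from $w_i$ to $w_k$, we find for all $i\neq j$
\begin{equation}\label{eq:ratio}
\sigma_i(w_k)-\sigma_j(w_k)=\lambda^{-1}(t_i-t_j)(1+O(1/R)).
\end{equation}
Let $\cf'$ consist of the new chart, $P'$ and $w_k$. By \eqref{eq:ratio}, it satisfies the required bound on $\delta(\cf')$.

\smallskip
\emph{The change of slope.}
Fix $w=O(\Lambda/R)$. Regard $b$, $A$, $B$ and $a$ as functions on the points $s=\sigma_0(w),\dots,\sigma_k(w)$, where $b$ takes the values $d\sigma_i(w)$. By \eqref{eq:sigma}, the values of $a$ and $1/B$ are bounded. Write $a[i,j]$ for the divided difference on $\sigma_i(w),\dots,\sigma_j(w)$, and similarly for the other functions. Applying (D3) to $A=aB$, we get for $j\geq1$
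\begin{equation}\label{eq:leibniz}
a[0,j]\,B[j,j]=A[0,j]-a[0,0]B[0,j]-\sum_{0<i<j}a[0,i]\,B[i,j].
\end{equation}
By hypothesis, $A[i,j]$ and $B[i,j]$ are $O(R^{j-i-1})$ when $1\leq j-i<k$. So there is a constant $C_1$ such that, for $1\leq j<k$,
\[
|a[0,j]|\leq C_1R^{j-1}+C_1\sum_{0<i<j}|a[0,i]|\,R^{j-i-1}.
\]
By induction on $j$, this yields
\begin{equation}\label{eq:lower}
|a[0,j]|\leq C_1(R+C_1)^{j-1},\qquad 1\leq j<k.
\end{equation}

Now take $j=k$ and $w=w_k$. As $k\geq2$, the first two terms on the right of \eqref{eq:leibniz} depend linearly on $b[0,k]=D(P')(w_k)$. After division by $B[k,k]$, this linear map is $J+O(1/R)$. Hence
\begin{equation}\label{eq:top}
|a[0,k](w_k)|\leq(1+C/R)\,|\lambda|\,\|E\|\,|D(P')(w_k)|+Ck(R+C_1)^{k-2}.
\end{equation}

\smallskip
\emph{The change of transversal.}
By (D2), the holomorphic function
\[
\Pi(w,s)=\sum_{j=0}^k a[0,j](w)\prod_{i<j}\bigl(s-\sigma_i(w)\bigr)
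\]
takes the value $d\varphi_i(z')$ at $x_i$. So $D(P)(z')$ is the divided difference at $t_0,\dots,t_k$ of $\Pi|_\ell$, viewed as a function of $t$. The term $j=k$ vanishes at $x_0,\dots,x_{k-1}$. Its contribution is therefore
\begin{equation}\label{eq:last}
a[0,k](w_k)\prod_{i<k}\frac{\sigma_k(w_k)-\sigma_i(w_k)}{t_k-t_i}.
\end{equation}

Let $\Pi_0$ be the sum of the other terms. We estimate it on the circle $|t-t_0|=\Lambda/R$ in $\ell$. Since $\Lambda^2\leq R$ and $|\lambda|^{-1}\leq q$, \eqref{eq:sigma} shows that $|s-\sigma_i(w)|\leq(q\Lambda+C)/R$ there. Put $p=(1+C_1/R)(q\Lambda+C)$. For large $\Lambda$ we have $2\leq q\Lambda\leq p\leq\Lambda-2$. By \eqref{eq:lower},
\[
|\Pi_0-a'|\leq\frac{C\Lambda}R+\frac{C_1}R\sum_{j=1}^{k-1}p^j\leq\frac{Cp^{k-1}}R
\]
on the circle. By (D4), the contribution of $\Pi_0$ has norm at most
\begin{equation}\label{eq:rest}
\frac\Lambda R\cdot\frac{Cp^{k-1}}R\cdot\Bigl(\frac R{\Lambda-2}\Bigr)^{k+1}\leq\frac{C}{\Lambda}R^{k-1}.
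\end{equation}

\smallskip
\emph{Conclusion.}
We combine \eqref{eq:ratio} with \eqref{eq:top}--\eqref{eq:rest}. For large $R$, the sequence $k\,q^k(1+C/R)^{2k}$ is bounded independently of $R$, so
\[
|D(P)(z')|\leq(1+C/R)^{k+1}|\lambda|^{1-k}\|E\|\,|D(P')(w_k)|+C\Bigl(\frac1R+\frac1\Lambda\Bigr)R^{k-1}.
\]
Multiply by $\delta(P)(z')^\theta$. This factor is at most $1$, and by \eqref{eq:ratio} it is also at most $(1+C/R)|\lambda|^\theta\delta(\cf')^\theta$. With \eqref{eq:gain} we obtain
\[
W_\theta(\cf)\leq(1+C/R)^{2k}q^{k/2}\,W_\theta(\cf')+C\Bigl(\frac1R+\frac1\Lambda\Bigr)R^{k-1}.
\]
Choose $\Lambda$ and $R$ so large that $(1+C/R)^2\leq q^{-1/4}$ and $C(1/R+1/\Lambda)\leq(1-\gamma)L$. Neither condition involves $k$. Since $q^{k/4}\leq\gamma$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Claim \ref{claim:all}]
Take $R$ and $c_0$ from Lemma \ref{lem:step}, and choose $\varepsilon>0$ with $\gamma c_0^{-\varepsilon}<1$. We use induction on $k$; the case $k=1$ is in Claim \ref{claim:low}.

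Let $k\geq2$. There is $\theta_0\in[0,1]$ with $k-1-\theta_0\geq\alpha$ such that $W_{\theta_0}$ is bounded on configurations of order $k$. For $k=2$, take $\theta_0=1-\alpha$ and use Claim \ref{claim:low}. For $k\geq3$, take $\theta_0=1$ and use (D1).

Put $\theta=\max(\theta_0-\varepsilon,0)$, and suppose that $W_\theta(\cf_0)>LR^{k-1}$ for some $\cf_0$. Then Lemma \ref{lem:step} can be applied again and again. It gives configurations $\cf_m$ with $\delta(\cf_m)\geq c_0^m\delta(\cf_0)$ and
\[
0<W_\theta(\cf_0)-LR^{k-1}\leq\gamma^mW_\theta(\cf_m)\leq(\gamma c_0^{-\varepsilon})^m\,\delta(\cf_0)^{-\varepsilon}\sup W_{\theta_0}.
\]
The right side tends to $0$, a contradiction. Hence $W_\theta\leq LR^{k-1}$. We now replace $\theta_0$ by $\theta$ and repeat. After finitely many rounds we reach $\theta=0$, which is \eqref{eq:all}.
\end{proof}

\begin{Claim}\label{claim:foliation}
There is a codimension one holomorphic foliation $\Fol$ on $\CP^n$ such that $M$ is a union of leaves of $\Fol$ and is disjoint from $\Sing(\Fol)$.
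\end{Claim}

\begin{proof}
Fix an adapted chart and put $\varepsilon=\min(r/2,1/(6R))$. Since $M$ is perfect, there are distinct plaques $\varphi_0,\varphi_1,\dots$ with $|\varphi_i(0)|<\varepsilon$. On the box $|z|,|t|<\varepsilon$ we have $|t-\varphi_i(z)|\leq1/(2R)$. By \eqref{eq:all}, the series
\[
a(z,t)=\sum_{k\geq0}D(\varphi_0,\dots,\varphi_k)(z)\prod_{i<k}\bigl(t-\varphi_i(z)\bigr)
\]
converges uniformly there. By (D2), it equals $d\varphi_i$ on the plaque $\varphi_i$. On any other plaque $\varphi$, the difference between $d\varphi$ and the sum of the first $k$ terms is $D(\varphi_0,\dots,\varphi_{k-1},\varphi)\prod_{i<k}(\varphi-\varphi_i)$, and this tends to $0$. So the holomorphic form $\eta=dt-a\cdot dz$ annihilates all plaques in the box.

A holomorphic germ at a point of $M$ that vanishes on $M$ is zero, because $M$ is perfect. It follows that $\eta\wedge d\eta=0$. It also follows that the local hyperplane fields $\ker\eta$ patch to a holomorphic hyperplane field on a connected neighborhood of $M$. In fixed affine coordinates, this field is described by $n-1$ meromorphic functions, and these are rational by Theorem \ref{thm:ext}. The resulting foliation of $\CP^n$ agrees with our field near $M$, so it is regular there.
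\end{proof}

If $n\geq3$, Claim \ref{claim:foliation} contradicts Theorem \ref{thm:high}. From now on $n=2$ and $X=\CP^2$, with the Fubini--Study form $\omega$.

\subsection{Third step}\label{step3}
We now construct a weight on the complement of $M$ whose form $F$ has zero trace for a complete K\"ahler metric.

Cover $M$ by finitely many foliated charts $V_j\simeq\Delta\times\Delta$ of $\Fol$, with coordinates $(z,t)$. Then $M\cap V_j=\Delta\times K_j$, where $K_j$ is closed in $\Delta$ and has no isolated points. The Poincar\'e form $T_j$ of $\Delta\setminus K_j$ defines a weight $\psi^j$ on $V_j\setminus M$ with $i\pa\opa\psi^j=T_j$. Take a smooth partition of unity on $X$ subordinate to the $V_j$ and $X\setminus M$. Use it to glue the $\psi^j$ and one smooth weight on $X$ into a weight $\psi^0$ on $X\setminus M$. Let $T_0,\Theta_0,F_0$ be its forms.

Let $\Omega$ be the union of the finitely many components of $X\setminus M$ that meet $S=\Sing(\Fol)$.

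\begin{Claim}\label{claim:metric}
For large $C_0$, the form $g=C_0\omega+\Theta_0$ is a complete K\"ahler metric on $\Omega$, uniformly equivalent to $\omega+T_0$. Moreover:
\begin{enumerate}
\item $|F_0|_g$ tends to $0$ at $M$. Near $M$, both $|F_0|_g$ and $\psi^0_z$ are square integrable for the volume form $dV$ of $g$.
\item The function $\tau=\tr_gT_0\geq0$ is bounded, has a positive lower bound near $M$, and has infinite integral over each component of $\Omega$.
\end{enumerate}
\end{Claim}

\begin{proof}
Put $g_0=\omega+T_0$. Near a point of $M\cap V_j$ we have $\psi^0=\psi^j+v$ with $v=\sum_l\chi_lu_l$. Here the $\chi_l$ belong to the partition of unity, and $u_l=\psi^l-\psi^j$ depends only on $t$. Compare both $T_j$ and $T_l$ with the Poincar\'e form of $D\setminus K_j$, where $D$ is a small common transversal. Lemma \ref{lem:poincare}(1) shows that $u_l$ and $|du_l|_{T_j}$ tend to $0$ at $K_j$ and are locally square integrable for $T_j$. Since $i\pa\opa u_l=(e^{u_l}-1)T_j$ and $F_0=i\pa\opa v-(e^v-1)T_j$, we get
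\[
|F_0|_{g_0}+|\psi^0_z|\lesssim\sum_l\bigl(|u_l|+|du_l|_{T_j}\bigr).
\]
The volume form of $g_0$ is comparable to $T_j\wedge i\,dz\wedge d\bar z$ here. This proves (1) with $g_0$ in place of $g$.

In particular, $-g_0/2\leq F_0\leq g_0/2$ outside a compact subset of $\Omega$. So $g=C_0\omega+T_0+F_0$ is equivalent to $g_0$ for large $C_0$. It is closed, and it is complete because a path that converges to a point of $M\cap V_j$ has infinite $T_j$-length.

Finally, $\tau$ is comparable to $\tr_\omega T_0/(1+\tr_\omega T_0)$, and $\tr_\omega T_0$ has a positive lower bound near $M$. Each component of $\Omega$ contains a point $(z_0,t_0)\in V_j$ arbitrarily close to a point of $M\cap V_j$. It then contains $\Delta\times O$, where $O\Subset\Delta$ is the largest disc about $t_0$ that misses $K_j$. Lemma \ref{lem:poincare}(2) gives $\int\tau\,dV=\infty$ on that component.
\end{proof}

\begin{Claim}\label{claim:liouville}
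There is $u\in C^\infty(\Omega,\mathbb R)$ with $\int_\Omega|\pa u|_g^2\,dV<\infty$ such that the weight $\psi=\psi^0+u$ satisfies $\tr_gF=0$.
\end{Claim}

\begin{proof}
We may work on one component of $\Omega$. Put $f=\tr_gF_0$ and $\Box u=\tr_g i\pa\opa u$. The equation reads
\begin{equation}\label{eq:liouville}
\Box u=\tau(e^u-1)-f.
\end{equation}
Since $g$ is K\"ahler, this is the Euler--Lagrange equation of the convex functional
\[
\mathcal E(u)=\int\Bigl(\tfrac12|\pa u|_g^2+\tau G(u)-fu\Bigr)dV,\qquad G(u)=e^u-1-u.
\]
We first bound $\mathcal E$ from below on compactly supported Lipschitz functions. We write $\|\cdot\|$ for the $L^2$ norm, and we use the elementary inequalities
\[
G(u)\geq\tfrac13\min(u^2,|u|),\qquad G(u)\geq|u|-1.
\]

By Claim \ref{claim:metric}, there is a compact set $Y_0$ outside which $\tau\geq c$ and $|f|\leq\tau/16$. There we have $|fu|\leq\frac14\tau G(u)+Cf^2$, and $f^2$ is integrable. Next choose a connected, smoothly bounded, relatively compact domain $Y_1\supset Y_0$ with
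\[
\int_{Y_1}\tau\,dV>4I,\qquad I=\int_{Y_0}|f|\,dV.
\]
Let $m$ be the mean of $u$ over $Y_1$. The Poincar\'e inequality on $Y_1$ gives
\[
\int_{Y_0}|fu|\,dV\leq I|m|+C\|\pa u\|,\qquad
\frac14\int_{Y_1}\tau G(u)\,dV\geq I|m|-C\|\pa u\|-C.
\]
Together these estimates yield
\begin{equation}\label{eq:coercive}
\mathcal E(u)\geq\tfrac14\|\pa u\|^2+\tfrac12\int\tau G(u)\,dV-C.
\end{equation}

Exhaust the component by smoothly bounded domains. On each of them, \eqref{eq:liouville} has a smooth solution $u_j$ with zero boundary values. Indeed, for large $C$ the solutions of $\Box u=C$ and $\Box u=-C$ with zero boundary values are a subsolution and a supersolution. By convexity, $\mathcal E(u_j)\leq\mathcal E(0)=0$. So \eqref{eq:coercive} bounds $\|\pa u_j\|$ and $\int\tau G(u_j)\,dV$, and the $u_j$ are bounded in $W^{1,2}_{\rm loc}$.

Since $\Box u_j\geq-\tau-f$, the mean value inequality bounds the $u_j$ from above on compact sets. The right side of \eqref{eq:liouville} is then locally uniformly bounded. By elliptic estimates, a subsequence converges smoothly on compact sets to a solution $u$, and $\|\pa u\|<\infty$ by Fatou's lemma.
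\end{proof}

\subsection{Fourth step}\label{step4}
It remains to apply Lemma \ref{lem:CW} to the weight $\psi$ of Claim \ref{claim:liouville}. Since $F$ is a real $(1,1)$-form of trace zero on a surface,
\[
F\wedge F=-c\,|F|_g^2\,dV
\]
for a universal constant $c>0$.

Let $\Omega'$ be $\Omega$ with a small neighborhood of $S$ removed. Near $M$, the leaf direction $\pa/\pa z$ has bounded $g$-length, because $T_0$ vanishes on it. So $|\psi_z|\lesssim|\psi^0_z|+|\pa u|_g$. By \eqref{eq:xi} and Claims \ref{claim:metric} and \ref{claim:liouville},
\[
\int_{\Omega'}|\xi|_\omega^2\,dV<\infty.
\]
Also, $\omega\lesssim g$, so \eqref{eq:xi} gives $|\xi|_g\lesssim|\xi|_\omega$ and $|\xi\wedge d\xi|_g\lesssim|\xi|_\omega^2$ on $\Omega'$.

Since $g$ is complete, there are $\chi_m\in C_c^\infty(\Omega)$ with $0\leq\chi_m\leq1$, with $\chi_m=1$ on $\Omega\setminus\Omega'$, and with $|d\chi_m|_g\leq1/m$. Lemma \ref{lem:CW}, applied to $\chi_m^2$, gives
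\begin{align*}
4\pi^2N_\Fol^2
&\leq-c\int_\Omega\chi_m^2|F|_g^2\,dV+\frac Cm\int_{\Omega'}\bigl(|\xi|_\omega^2+\chi_m|F|_g|\xi|_\omega\bigr)dV\\
&\leq\frac{C}m\int_{\Omega'}|\xi|_\omega^2\,dV.
\end{align*}
Letting $m\to\infty$, we obtain $N_\Fol^2\leq0$. But $N_\Fol^2=(d+2)^2>0$. This contradiction proves the Main Theorem. \qed

\begin{Remark}
After perfectness has been established, $\Sigma$ enters only through Claim \ref{claim:low}. So no perfect minimal lamination of $\CP^n$ satisfies those two estimates with an exponent $\alpha$ as in \eqref{eq:alpha}. The last two steps apply to any nonempty compact invariant set of a foliation of $\CP^2$ that avoids the singular points and has perfect transversals. Since the normal bundle of a compact leaf would be flat, which is impossible in $\CP^2$, they also answer the question of \cite{CLS}.

The exponent in \eqref{eq:alpha} depends on the lamination through $r$. We make no claim about hypersurfaces that are of class $C^{1,\alpha}$ for only one given $\alpha<1$.
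\end{Remark}

\end{document}
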